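\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T^2}
\newcommand{\R}{\mathbb R}
\newcommand{\J}{\mathbb J}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\ep}{\varepsilon}
\newcommand{\df}{{\mathrm d}}
\allowdisplaybreaks

\begin{document}

\title[Large deviations beyond blow-up]{Dean--Kawasaki Equation with Biot--Savart and Keller--Segel Interactions: Large Deviations beyond Blow-up}
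\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study large deviations for the Dean--Kawasaki equation on the two-dimensional torus, with Biot--Savart and Keller--Segel interactions of arbitrary strength. The noise is white, the solution is the empirical measure of $N$ particles, and the cutoff of the kernel is removed as $N\to\infty$. Above the critical strength $8\pi$ the density can collapse into Dirac masses, which then move, grow and merge. We find an explicit rate function on measure-valued paths and prove the upper bound. We prove the matching lower bound at every path on which no Dirac mass of exactly the critical size dissolves, with no regularity assumed of the path or the control. For a class of initial data available at every strength, this gives the full large deviation principle. The proof does not use uniqueness for the skeleton equation.
\end{abstract}

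\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Macroscopic fluctuation theory \cite{BDGJL} assigns a quadratic cost to each evolution of the density of a diffusive particle system. For Keller--Segel attraction in two dimensions it meets an obstacle. Above a critical strength the density can collapse in finite time into Dirac masses, and the usual cost loses its meaning. This paper finds the cost of such evolutions and proves that it governs their probabilities.

Let $G$ be the Green function of $\T=\R^2/\mathbb Z^2$, so that $-\Delta G=\delta_0-1$, and let $\J$ be the rotation by $\pi/2$. For $\chi>0$ and $\kappa\in\R$ put
\[
V=(\chi+\kappa\J)\nabla G,\qquad V(0)=0,\qquad m_*=\frac{8\pi}{\chi}.
\]
Fix a smooth function $\vartheta:[0,\infty)\to[0,1]$ that vanishes near $0$ and equals one on $[1,\infty)$. Write $\vartheta_\gamma(x)=\vartheta(|x|/\gamma)$ and $V_\gamma=\vartheta_\gamma V$. We consider
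\begin{equation}\label{particles}
dX^i_t=V_{\gamma_N}*\mu^N_t(X^i_t)\,dt+\sqrt2\,dB^i_t,\qquad \mu^N_t=\frac1N\sum_{i=1}^N\delta_{X^i_t},
\end{equation}
with $\gamma_N\to0$. By It\^o's formula, $\mu^N$ is a martingale solution of the Dean--Kawasaki equation with space--time white noise $\xi$ (see \cite{KLR}):
\[
\partial_t\mu=\Delta\mu-\nabla\cdot(\mu\,V_{\gamma_N}*\mu)-\sqrt{2/N}\,\nabla\cdot(\sqrt\mu\,\xi).
\]

The initial law is a probability measure $\rho_0=\nu_0+\sum_jm^0_j\delta_{a_j^0}$. Here $\nu_0\ne0$ has a bounded density, the sum may be empty, and $m_j^0\ge m_*$. Exactly $\lfloor Nm_j^0\rfloor$ particles start at $a_j^0$. The others start independently with law $\nu_0/|\nu_0|$.

\subsection{Main Results}
Fix $T>0$ and let $\cX=C([0,T];\mathcal P(\T))$. Write $\mu^\df$ for the non-atomic part of a measure $\mu$, and set
\[
\Gamma_\phi(x,y)=\tfrac12\big(\nabla\phi(x)-\nabla\phi(y)\big)\cdot V(x-y),\qquad
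\cA(\mu,\phi)=\mu^\df(\Delta\phi)+\iint_{x\ne y}\Gamma_\phi\,d\mu\,d\mu .
\]
An atom of mass at least $m_*$ is called a \emph{condensate}.

\begin{definition}
A path $\mu\in\cX$ solves the \emph{skeleton equation} with control $b\in L^2(\mu_t\,dt;\R^2)$ if, for almost every $t$, all atoms of $\mu_t$ are condensates, and if
\begin{equation}\label{ske}
\frac d{dt}\mu_t(\phi)=\cA(\mu_t,\phi)+\mu_t(b\cdot\nabla\phi)\qquad\text{for all }\phi\in C^\infty(\T).
\end{equation}
\end{definition}

Let $\cI_0(\mu_0)$ be the relative entropy $H(\mu_0|\rho_0)$ if $\mu_0$ and $\rho_0$ have the same atomic part, and $+\infty$ otherwise. The rate function is
\[
\cI(\mu)=\cI_0(\mu_0)+\inf\Big\{\frac14\int_0^T\!\!\int|b|^2\,d\mu_t\,dt:\ \mu\text{ solves the skeleton equation with control }b\Big\}.
\]
On paths with smooth densities this is the action of Dawson and G\"artner \cite{DG}.

A condensate of $\mu_s$ at $a$, with $s<T$, \emph{persists} if for each $r>0$ the ball $B_r(a)$ contains a condensate of $\mu_t$ for all $t>s$ close enough to $s$. Let $\cC\subset\cX$ be the set of paths all of whose condensates persist.

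\begin{theorem}[Large deviations beyond blow-up]\label{main}
Let $\chi>0$, $\kappa\in\R$ and $\gamma_N\to0$. The function $\cI$ has compact sublevel sets, and for every closed $F\subset\cX$,
\begin{equation}\label{UB}
\limsup_{N\to\infty}\frac1N\log\PP(\mu^N\in F)\le-\inf_F\cI .
\end{equation}
If also $N\gamma_N^2\to\infty$, then for every open $O\subset\cX$,
\begin{equation}\label{LB}
\liminf_{N\to\infty}\frac1N\log\PP(\mu^N\in O)\ge-\inf_{O\cap\cC}\cI .
\end{equation}
\end{theorem}

Paths in $\cC$ may blow up several times, and their condensates may absorb mass and collide. The next theorem shows how little the class leaves out.

\begin{theorem}[Structure of condensates]\label{structure}
Let $\cI(\mu)<\infty$ and let $b$ be a control for $\mu$.
\begin{enumerate}
\item At every time, every atom of $\mu_t$ is a condensate.
\item A condensate persists if its mass is larger than $m_*$. All condensates persist if $b$ is Lipschitz in $x$, uniformly in $t$.
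\item A condensate of $\mu_s$ that persists continues on some interval $[s,s+h]$ as a single condensate. Its mass $m(t)$ is continuous and nondecreasing. Its position $a$ lies in $H^1$ and satisfies $\dot a=V*\mu_t(a)+b_t(a)$.
\end{enumerate}
\end{theorem}

Thus a condensate does not diffuse, and moving it costs $\frac14m|\dot a-V*\mu(a)|^2$ per unit time.

\begin{corollary}[Full LDP]\label{full}
Let $\gamma_N\to0$ and $N\gamma_N^2\to\infty$. Suppose that $|\nu_0|<m_*$ and that $m_j^0>m_*$ for all $j$. Then $\mu^N$ satisfies the full large deviation principle in $\cX$, with speed $N$ and good rate function $\cI$.
\end{corollary}

The corollary covers all bounded initial densities when $\chi<8\pi$. For every $\chi>8\pi$ it covers accretion and coalescence from condensed initial data.

\begin{remark}\label{gap}
A path of finite rate lies outside $\cC$ only if a condensate of mass \emph{exactly} $m_*$ dissolves. We do not prove the lower bound at such paths. The lower bound also requires the cutoff to exceed the typical distance between particles. We do not treat the equation with coloured noise.
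\end{remark}

\subsection{Related Literature}
Large deviations for the Dean--Kawasaki equation with coloured noise were developed by Fehrman and Gess \cite{FG}. Ji, Sun and Wu \cite{JSW} treated the kernel $V$; in their notation $\chi=-\kappa_1$ and $\kappa=-\kappa_2$. They assume that the attraction is small, and their lower bound is restricted to paths in $L^\infty_tW^{1,p}_x$ with $p>2$. Ji \cite{Ji} then proved the full principle for that equation when $\chi<8\pi$. For particles, the theorem of \cite{DG} was extended to subcritical singularities in \cite{HHMT}, to point vortices in \cite{CG}, and to repulsive sub-Coulomb interactions in \cite{HC}. None of these works allows the density to blow up.

The motion of condensates was derived formally by Vel\'azquez \cite{Vel}. Measure solutions with a defect on the diagonal are due to Poupaud \cite{Pou}, and were adapted to the Keller--Segel equation by Dolbeault and Schmeiser \cite{DS}; see also \cite{LSV}. Ha\v skovec and Schmeiser \cite{HS} obtained them as limits of regularized particle systems. The system without cutoff has been constructed up to its explosion time \cite{FJ,FT,Tar}, and its mean-field limit is studied in \cite{BJW,CRS}. We know of no earlier large deviation result past the blow-up time.

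We borrow the symmetrized weak form and the principle that small local mass gives regularity \cite{SS,LSV}, the diagonal defect \cite{Pou,DS}, the use of truncated second moments \cite{BCKZ}, and the entropy method for lower bounds \cite{Mar}.

\subsection{Key ideas and technical comments}
{\bf The defect.} Limits of \eqref{particles} solve an equation with an unknown defect at each atom. A two-point test function shows that the defect cancels the diffusion of the atom exactly. This gives \eqref{ske} and the upper bound.

{\bf A lower bound without uniqueness.} The lower bounds in \cite{FG,JSW,Ji} rest on uniqueness for the skeleton equation. We instead construct a process whose marginals follow $\mu$ at nearly optimal cost. Its particles use the drift of $\mu$ until they come within distance $r$ of a condensate. They then enter a moving box, in which they collapse under their own attraction. Only the mass and the second moment of the box are needed.

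{\bf Regularity near a condensate.} The field of a condensate is not square integrable, so small errors in the mass of a box could have a large cost. A bounded, scale-invariant function of two particles shows that $\int|x-a|^{-1}d\mu^\df_t$ is square integrable in time, starting from the blow-up time itself. This controls all the errors.

\subsection{Criticality of the skeleton equation}
The second moment of an isolated non-atomic cluster of mass $m$ changes at rate $4m(1-m/m_*)$, at every scale. An $L^2$ control is negligible at small scales. Hence light clusters spread and heavy ones stay collapsed. At $m=m_*$ the two effects cancel, which explains the exception in Remark~\ref{gap}.

\subsection{Structure of the paper}
Section~\ref{s2} identifies the defect, and Section~\ref{s3} proves two local estimates. Section~\ref{s4} proves Theorem~\ref{structure} and Corollary~\ref{full}. The lower and upper bounds are proved in Sections~\ref{s5} and~\ref{s6}.

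\subsection{Use of notations}
The mass of a measure $\sigma$ is $|\sigma|$, and $\cU[\sigma](x)=\int|x-y|^{-1}\sigma(dy)$. We write $\|b\|_t=\|b_t\|_{L^2(\mu_t)}$, and metrize $\mathcal P(\T)$ by the $1$-Wasserstein distance. The constants $c,C>0$ depend only on the kernel. The constants $C'$ may also depend on the path and on the radius $r_0$ of Section~\ref{s4}.

\section{Preliminaries}\label{s2}

On $(-1,1)^2$ we have $V=V_0+V_1$, where $V_1$ is smooth and odd and
\[
V_0(x)=-\frac1{2\pi}(\chi+\kappa\J)\frac{x}{|x|^2}.
\]
Hence $|\Gamma_\phi|\le C\|\nabla^2\phi\|_\infty$, and solutions of \eqref{ske} satisfy
\begin{equation}\label{cont}
|\mu_{t'}(\phi)-\mu_t(\phi)|\le C\|\nabla^2\phi\|_\infty|t'-t|+\|\nabla\phi\|_\infty|t'-t|^{1/2}\|b\|_{L^2(\mu_tdt)}.
\end{equation}
Expanding in Fourier series, we may apply \eqref{ske} to test functions $\phi(x-z(t))$ with $z\in H^1$, and to smooth functions of two variables integrated against $\mu_t\otimes\mu_t$. The Hardy--Littlewood--Sobolev inequality gives
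\begin{equation}\label{HLS}
\int\cU[\sigma]^2\,d\sigma'\le C\|\sigma'\|_2\|\sigma\|_{4/3}^2\le C\|\sigma'\|_2\|\sigma\|_2\,|\sigma| .
\end{equation}

When $\cI_0(\mu_0)<\infty$, we extend paths from $\mu_0$ to $t\in[-1,0)$ by freezing the atoms and setting $\mu^\df_t=e^{|t|\Delta}\mu_0^\df$. For $t<0$ the path then solves \eqref{ske} with no interaction and with control $2\nabla\log\mu^\df_t$. This control is square integrable because $\mu_0^\df$ has finite entropy.

We use the \emph{superposition principle} \cite[Theorem 2.5]{Tre}. It states that a weakly continuous probability solution of a Fokker--Planck equation on $\R^d$, whose coefficients are integrable against it in space and time, is the family of marginals of a solution of the associated martingale problem. It applies on $\T$ after an embedding.

Replace the diagonal of $\T\times\T$ by the circles of directions $e=\lim(x-y)/|x-y|$. This gives a compact space on which $\Gamma_\phi$ is continuous, with
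\[
\Gamma_\phi(a,e)=-\frac1{4\pi}\nabla^2\phi(a)e\cdot(\chi+\kappa\J)e .
\]
Given sub-probability measures $\lambda_a$ on the circle, put
\[
\cA^\lambda(\mu,\phi)=\mu(\Delta\phi)+\iint_{x\ne y}\Gamma_\phi\,d\mu\,d\mu+\sum_a\mu(\{a\})^2\int\Gamma_\phi(a,e)\,\lambda_a(de).
\]
Suppose that $\gamma_n\to0$ and $\mu^n_t\rightharpoonup\mu_t$ for almost every $t$. Along a subsequence, the measures $\vartheta_{\gamma_n}(x-y)\mu^n_t(dx)\mu^n_t(dy)\,dt$ converge on the enlarged space. The projection of the limit is dominated by $\mu_t\otimes\mu_t\,dt$, and equals it off the diagonal. So for some $\lambda_{t,a}$, weakly in time,
\begin{equation}\label{relax}
\mu^n_t(\Delta\phi)+\iint\vartheta_{\gamma_n}\Gamma_\phi\,d\mu^n_t\,d\mu^n_t\ \rightharpoonup\ \cA^{\lambda_t}(\mu_t,\phi).
\end{equation}
If all atoms are condensates, then $\cA=\cA^\lambda$ with $\lambda_a$ uniform of mass $m_*/\mu(\{a\})$. Hence the same conclusion holds for $\cA(\mu^n_t,\phi)$ when the $\mu^n$ solve the skeleton equation.

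\begin{lemma}\label{defect}
Let $\mu_t$ be measures of mass at most one. Suppose that $\partial_t\mu=\cA^\lambda(\mu,\cdot)-\nabla\cdot J+\sigma$ in distributions, for finite space--time measures $J$ and $\sigma$. Then for almost every $t$ we have $\cA^{\lambda_t}(\mu_t,\cdot)=\cA(\mu_t,\cdot)$, and every atom satisfies $\mu_t(\{a\})|\lambda_{t,a}|=m_*$. In particular every atom is a condensate.
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(\R^2)$ be even, with $\psi(0)=0$ and $\nabla^2\psi(0)=S$. For $\zeta\in C^\infty(\T)$ put
\[
\phi_{r,t}(x)=\int r^2\psi\Big(\frac{x-y}r\Big)\big(\zeta(x)+\zeta(y)\big)\mu_t(dy).
\]
The function $\mu_t(\phi_{r,t})$ is $O(r^2)$. Its time derivative is $2\cA^{\lambda_t}(\mu_t,\phi_{r,t})$, up to a measure of total variation $O(r)$.

As $r\to0$, we have $\nabla\phi_{r,t}\to0$ uniformly and $\nabla^2\phi_{r,t}(x)\to2\zeta(x)\mu_t(\{x\})S$ boundedly. So $\Gamma_{\phi_{r,t}}\to0$ boundedly off the diagonal. Write $m_a=\mu_t(\{a\})$. Dominated convergence gives, for almost every $t$,
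\[
\sum_a\zeta(a)m_a\Big[m_a\operatorname{tr}S-\frac{m_a^2}{4\pi}\int Se\cdot(\chi+\kappa\J)e\,\lambda_{t,a}(de)\Big]=0 .
\]
Since $\zeta$ and $S$ are arbitrary, each bracket vanishes for every symmetric $S$. This is the first assertion, and $S=\mathrm{Id}$ gives the second.
\end{proof}

\section{Local estimates}\label{s3}

\subsection{Small mass gives square integrability}

\begin{lemma}\label{L2}
For each $C_0$ there are $\ep_0,C>0$ with the following property. Let $\varrho\le1/32$, and let $\mu_t$ be weakly continuous measures of mass at most one. Suppose that for $|t-t_0|\le2\varrho^2$ we have $\mu_t(B_{8\varrho})\le\ep_0$ and
\[
\frac d{dt}\mu_t(\phi)=\mu_t(\Delta\phi+u\cdot\nabla\phi)+\frac12\iint_{x\ne y}\big(\nabla\phi(x)-\nabla\phi(y)\big)\cdot k_t(x,y)\,d\mu_t\,d\mu_t
\]
for $\phi\in C_c^2(B_{8\varrho})$, where $|k_t(x,y)|\le C_0/|x-y|$. Put
\[
\bar m=\varrho^{-2}\int_{t_0+\varrho^2}^{t_0+2\varrho^2}\mu_t(B_{8\varrho})\,dt,\qquad E=\int_{|t-t_0|\le2\varrho^2}\int_{B_{8\varrho}}|u|^2\,d\mu_t\,dt .
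\]
Then $\mu$ has a density on $Q=\{|t-t_0|\le\varrho^2\}\times B_\varrho$, and $\iint_Q\mu^2\le C(\bar m^2+E)$.
\end{lemma}

\begin{proof}
By scaling we take $\varrho=1$ and $t_0=0$. Let $\|u\|$ be the norm of $u$ in $L^2(B_8,\mu_t)$.

{\bf Step 1: the mass.} Let $q=(16-|x|^2)_+$, so that $\Delta q^4\ge cq^2-Cq^4$. Test the equation with $q^4$. Pairs inside $B_8$ contribute at most $C\ep_0\mu_t(q^2)$. The other pairs contribute at most $C\mu_t(q^3)$, and the drift at most $C\mu_t(|u|q^3)$. For small $\ep_0$, Young's inequality gives
\[
\frac d{dt}\mu_t(q^4)\ge-C\mu_t(q^4)-C\|u\|^2 .
\]
Hence $\alpha:=\sup_{-2\le t\le1}\mu_t(B_3)\le\min\{\ep_0,C(\bar m+E)\}$.

{\bf Step 2: the energy.} Let $\zeta(t,x)\in[0,1]$ be the square of a smooth cutoff that equals one on $Q$ and is supported in $\{t>-2\}\times B_2$. For $\delta\in(0,1)$ let $\eta=1_{B_\delta}/(\pi\delta^2)$ and $\Phi(x)=\log6-\frac12\log(|x|^2+\delta^2)$. Define
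\[
\phi=\Phi*(\zeta\mu),\qquad Z=\mu(\zeta\phi)\ge0,\qquad\rho=\eta*(\zeta\mu),\qquad H(w)=\int\frac{\sqrt{\zeta(x)}\,\mu(dx)}{\delta+|x-w|}.
\]
Since $-\Delta\Phi=2\delta^2(|x|^2+\delta^2)^{-2}\ge c\,\eta*\eta$, we have $\mu(\zeta\Delta\phi)\le-c\|\rho\|_2^2$.

Let $\rho'=\eta*(\sqrt\zeta\mu)$. Then $H(w)\le C\cU[\rho'](w')$ for $|w-w'|\le\delta$, and $\|\rho'\|_{4/3}^2\le\alpha\|\rho\|_2$ by H\"older's inequality. From \eqref{HLS} and the bound $\Phi\le C(\delta+|x|)^{-1/4}$ we obtain
\begin{equation}\label{three}
\mu(\zeta H^2)\le C\alpha\|\rho\|_2^2,\qquad|\nabla\phi|\le CH,\qquad\sup_{B_3}\phi\le C\|\rho\|_{4/3}\le C(\alpha\|\rho\|_2)^{1/2}.
\end{equation}

For $w\in B_2$ put $F(x)=\nabla_x(\zeta(x)\Phi(x-w))$ and $d_x=\delta+|x-w|$. We have $|\nabla\zeta|\le C\sqrt\zeta$ and $|\nabla\Phi(x-w)-\nabla\Phi(y-w)|\le C|x-y|/(d_xd_y)$. So for $x,y\in B_3$,
\[
\frac{|F(x)-F(y)|}{|x-y|}\le C\Big[\frac{\sqrt{\zeta(x)\zeta(y)}}{d_xd_y}+\frac{\sqrt{\zeta(x)}}{d_x}+\frac{\sqrt{\zeta(y)}}{d_y}+\Phi(x-w)+\Phi(y-w)\Big].
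\]
Integrate this against $\mu(dx)\mu(dy)(\zeta\mu)(dw)$; the first term gives $\mu(\zeta H^2)$. Pairs with one point outside $B_3$ contribute at most $C\mu(|\nabla(\zeta\phi)|)$. With \eqref{three} we find
\[
\dot Z\le-(c-C\alpha)\|\rho\|_2^2+C\big(\sqrt\alpha+\|u\|\big)\big(\sqrt\alpha\,\|\rho\|_2+\alpha\|\rho\|_2^{1/2}\big)
\le-\frac c2\|\rho\|_2^2+C\alpha\big(\alpha+\|u\|^2\big).
\]
Integrate over $[-2,1]$, using $Z(-2)=0$, and let $\delta\to0$. This gives $\iint_Q\mu^2\le C\alpha(\alpha+E)$, and Step~1 concludes the proof.
\end{proof}

\subsection{A local virial identity}
Let $g(s)=\int(t-s)_+g''(t)\,dt$, where $g''$ is smooth, has integral one, is positive exactly on $(\frac12,\frac32)$, is even about $1$, and is nonincreasing on $[1,\infty)$. For $y\in\R^2$ put
\[
f(y)=g(|y|^2),\quad p(y)=-g'(|y|^2),\quad\omega(y)=p(y)-f(y)+|y|^2g''(|y|^2),\quad\varsigma(y)=\min\{|y|,|y|^{-2}\}.
\]
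On the \emph{inner disc} $\{|y|^2\le\frac12\}$ we have $f=1-|y|^2$, $p=1$ and $\omega=|y|^2$. Everywhere $p\ge f$ and $|\nabla f|^2+|y||\nabla f|\le C\omega$. For $|y|\ge\frac12$,
\begin{equation}\label{edge}
p(y)+\sup_{s\ge|y|^2}g''(s)\le C\omega(y).
\end{equation}
Write $f_R=f(\cdot/R)$.

\begin{lemma}\label{virial}
Let $\mu\in\mathcal P(\T)$ and $R\le1/32$, and let $z$ be a critical point of $f_R*\mu$. With $y=(x-z)/R$, let $P,\Omega,\Sigma$ be the integrals of $p,\omega,\varsigma$ against $\mu$. Suppose that all atoms in the support of $f$ lie in the inner disc, and let $m_j$ be their masses. Then
\[
R^2\cA\big(\mu,f_R(\cdot-z)\big)=\frac4{m_*}\Big[P(P-m_*)-\sum_jm_j(m_j-m_*)\Big]+4\int|y|^2g''\,d\mu+O\big(\Omega(\Sigma+R^2)\big).
\]
\end{lemma}

\begin{proof}
Since $\int\nabla f\,d\mu=0$, we may subtract a constant from the smooth field $V_1*\mu$. Its contribution is therefore $O(R^2\Omega)$.

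For the same reason we may replace the kernel of $V_0$, in the rescaled variables, by
\[
\tilde\Gamma(x,y)=\tfrac12\big(\nabla f(x)-\nabla f(y)\big)\cdot V_0(x-y)+\tfrac12\nabla f(x)\cdot\Lambda(y)+\tfrac12\nabla f(y)\cdot\Lambda(x),\qquad\Lambda=(1-p)V_0 .
\]
Let $D=\tilde\Gamma-\frac4{m_*}p(x)p(y)$. We claim that
\begin{equation}\label{pointwise}
|D(x,y)|\le C\big(\omega(x)\varsigma(y)+\omega(y)\varsigma(x)\big).
\end{equation}
Assume $|y|\le|x|$, and note that $\frac12\nabla f(x)\cdot V_0(x)=\frac4{m_*}p(x)$. There are four cases.
\begin{itemize}
\item If $x$ lies in the inner disc, then $D=0$.
\item If $x$ lies outside it and $|y|\le\frac12$, then
\[
2D=\big(\nabla f(x)-\nabla f(y)\big)\cdot\big(V_0(x-y)-V_0(x)\big)-p(x)\nabla f(y)\cdot V_0(x).
\]
Hence $|D|\le C(p(x)|y|+|y|^2|x|^{-2})$.
\item If $|y|>\frac12$ and $|x|\le3$, then \eqref{edge} gives $|\nabla f(x)-\nabla f(y)|\le C\omega(y)|x-y|$. Every term is then $O(\omega(y))$.
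\item If $|y|>\frac12$ and $|x|>3$, then $2D=\nabla f(y)\cdot(V_0(x)-V_0(x-y))=O(\omega(y)|x|^{-2})$.
\end{itemize}
This proves \eqref{pointwise}. The interaction term is thus $\frac4{m_*}(P^2-\sum_jm_j^2)+O(\Omega\Sigma)$. Finally $\Delta f=-4p+4|y|^2g''$, so $\mu^\df(\Delta f)=-4(P-\sum_jm_j)+4\int|y|^2g''\,d\mu$.
\end{proof}

\section{Structure of condensates}\label{s4}

In this section $\cI(\mu)<\infty$ and $b$ is a control for $\mu$. Let $a_0$ be an atom of $\mu_s$ of mass $m_0$. Let $\ep>0$ be small in terms of the kernel and $m_0$. Choose $r_0$, and then $h$, such that for $|t-s|\le3h$,
\begin{equation}\label{setup}
\mu_t(B_{4r_0}(a_0))\le m_0+\ep,\qquad\mu_t\big(B_{4r_0}(a_0)\setminus B_{r_0/2}(a_0)\big)\le\ep,\qquad\int_{|t-s|\le3h}\|b\|_t^2\,dt\le\ep^2 .
\end{equation}
For $R\le\ep r_0$ put
\[
w_R(t)=\max_{|z-a_0|\le r_0}f_R*\mu_t(z).
\]
Then $w_R(s)\ge m_0$. As $R\to0$, $w_R(t)$ decreases to the mass of the largest atom of $\mu_t$ in $\bar B_{r_0}(a_0)$. The function $w_R$ is absolutely continuous. For almost every $t>0$ and any maximizer $z$,
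\begin{equation}\label{wdot}
\dot w_R=\cA+\mu_t\big(b\cdot\nabla f_R(\cdot-z)\big),\qquad\big|\mu_t\big(b\cdot\nabla f_R(\cdot-z)\big)\big|\le CR^{-1}\Omega^{1/2}\|b\|_t,
\end{equation}
where $\cA=\cA(\mu_t,f_R(\cdot-z))$.

Suppose that $w_R(t)\ge m_0-\ep$. Then $z$ is an interior maximum, and the integral of $1-f$ over $B_{4r_0}(a_0)$ is at most $2\ep$. So $\Sigma\le C\sqrt\ep$ and $\Omega+|P-m_0|\le C\ep$. Moreover, every condensate in $B_{4r_0}(a_0)$ lies in the inner disc. Lemma~\ref{virial} therefore applies for almost every such $t$.

If $B_{4r_0}(a_0)$ contains no atom, the inequality $P(P-m_*)\ge m_*(P-m_*)$ gives
\begin{equation}\label{noatom}
R^2\cA=\frac4{m_*}m_0(m_0-m_*)+O(\ep),\qquad R^2\cA\ge4(w_R-m_*)+2\Omega .
\end{equation}
If it contains an atom, then with $P^\df=\int p\,d\mu^\df_t$,
\begin{equation}\label{atom}
R^2\cA\ge c\,(\Omega+P^\df).
\end{equation}
Indeed, the bracket in Lemma~\ref{virial} is at least $m_*P^\df+\sum_{j\ne k}m_jm_k$. The diffuse part of $\Omega$ is at most $P^\df+\int|y|^2g''\,d\mu_t$. If there are several atoms, the sum dominates $\Omega$. If there is one atom, at $y_1$, then $\int\nabla f\,d\mu_t=0$ gives $m_1|y_1|\le CP^\df$, which controls its share of $\Omega$.

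\begin{proof}[Proof of Theorem~\ref{structure}(1) and (2)]
Part (1) holds at time $0$. Suppose that $s>0$ and $m_0+\ep<m_*$. Then \eqref{noatom} gives $\dot w_R\le-c'R^{-2}+C\|b\|_t^2$, with $c'>0$, as long as $w_R\ge m_0-\ep$. By \eqref{setup}, this condition is preserved backwards in time from $s$. So $w_R$ exceeds one before time $s$ when $R$ is small, which is absurd.

If $m_0-\ep>m_*$, then \eqref{wdot}--\eqref{atom} give $\dot w_R\ge-C\|b\|_t^2$ as long as $w_R\ge m_0-\ep$. So $w_R\ge m_0-\ep$ on $[s,s+3h]$ for all small $R$. Since $r_0$ is arbitrarily small, the condensate persists.

If $b$ is Lipschitz, we may subtract $b(z)$ in \eqref{wdot}, and the control term is $O(\Omega)$. For small $R$ we get $R^2\dot w_R\ge\min\{0,4(w_R-m_*)\}$. Hence $w_R\ge m_*$ is preserved.
\end{proof}

Now suppose that the condensate at $a_0$ persists. After decreasing $h$ we may assume that $s+3h\le T$, and that \eqref{atom} applies on $[s,s+3h]$ as long as $w_R\ge m_0-\ep$. As above, $w_R\ge m_0-\ep$ throughout this interval. Let $R\to0$ and use part (1). Writing $\nu=\mu^\df$, we obtain
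\[
\mu_t=m(t)\delta_{a(t)}+\nu_t\ \text{ on }B_{4r_0}(a_0),\qquad m(t)\ge m_*,\qquad\nu_t(B_{4r_0}(a_0))\le2\ep ,
\]
and $a$ is continuous. Put
\[
\cN=\int\frac{\nu_t(dx)}{|x-a|},\qquad\cN_R=\int\frac{R\,\nu_t(dx)}{(R+|x-a|)^2},\qquad U_R=\int_{|x-a|\ge4R}V(a-x)\,\mu_t(dx).
\]

\begin{proposition}\label{epoch}
On $[s,s+3h]$ the following hold.
\begin{enumerate}
\item[(a)] $\int\nu_t(B_R(a))\,dt\le C'R^2$ for all $R>0$.
\item[(b)] The maximizer $z_R$ is unique and lies in $H^1$. It satisfies $|z_R-a|\le CR\,\nu_t(B_{4R}(a))$ and
\[
|\dot z_R-b(a)-U_R|\le C\cN_R+C\nu_t(B_{4R}(a))^{1/2}\|b\|_t+C'R .
\]
\item[(c)] $\cN\in L^2(dt)$.
\item[(d)] The mass $m$ is continuous and nondecreasing, and $\sup_t\nu_t(B_R(a))\to0$ as $R\to0$.
\item[(e)] $\nu\in L^2([s,s+2h]\times B_{r_0/2}(a_0))$.
\end{enumerate}
\end{proposition}

By (b), (c) and dominated convergence, $z_R\to a$ in $H^1$ and $\dot a=V*\mu_t(a)+b(a)$. So the proposition contains Theorem~\ref{structure}(3).

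\begin{proof}
{\bf (a).} We have $|z_R-a|\le CRP^\df\le R/8$, so $P^\df\ge\nu_t(B_{R/4}(a))$. By \eqref{wdot} and \eqref{atom}, $\dot w_R\ge cR^{-2}P^\df-C\|b\|_t^2$. Integrating gives (a) for small $R$, and large $R$ are trivial.

{\bf (b).} On $B_{R/4}(a)$ the Hessian of $f_R*\mu_t$ is $R^{-2}(-2m\,\mathrm{Id}+O(\ep))$. So $z_R$ is unique, and it lies in $H^1$ by the implicit function theorem. Let $\xi(y)=y\,p(y/R)$, evaluated at $y=x-z_R$. Differentiating $\int\xi\,d\mu_t=0$ gives
\[
\Big(\int\nabla\xi\,d\mu_t\Big)\dot z_R=\nu_t(\Delta\xi)+\int\nabla\xi\,b\,d\mu_t+\iint_{x\ne x'}\Gamma_\xi\,d\mu_t\,d\mu_t .
\]
The matrix on the left is $m\,\mathrm{Id}+O(\nu_t(B_{4R}(a)))$, and $|\nabla^2\xi|\le C/R$. Every pair of distinct points in $B_{4R}(a)$ involves $\nu_t$, so these pairs and the first term contribute $O(\cN_R)$. If $x$ lies in the support of $\xi$ and $|x'-a|\ge4R$, then $V(x-x')=V(a-x')+O(R|x'-a|^{-2})$. This gives (b).

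{\bf (c).} Fix $R$ and write $y=x-z_R$. Let $\theta$ be a radial cutoff, equal to one for $2R\le|y|\le r_0$ and supported in $R\le|y|\le2r_0$, with $|y||\nabla\theta|+|y|^2|\nabla^2\theta|\le C$. Define
\[
\Psi(y,y')=\theta(y)\theta(y')\frac{|y||y'|}{|y|^2+|y'|^2},\qquad Z=\iint\Psi\,d\mu_t\,d\mu_t\in[0,1],
\]
\[
n=\int_{|y|\le3r_0}\frac{d\nu_t}{R+|y|},\qquad n'=\int_{2R\le|y|\le r_0}\frac{d\nu_t}{|y|},\qquad n_0=\frac{\nu_t(B_{3R}(a))}R+\frac1{r_0}.
\]
Then $n\le n'+n_0$, and $\int n_0^2\,dt\le C'$ by (a). The function $\psi=\Psi(\cdot,y')$ satisfies
\[
|\nabla\psi|\le\frac C{|y'|},\qquad|\nabla^2\psi(y)|\le\frac C{|y||y'|}.
\]
We split $\dot Z$ into three parts.

\emph{Diffusion and the field of the condensate.} Put $\beta=\chi m/(2\pi)\ge4$ and $u=\log(|y|/|y'|)$. Where $\theta(y)=\theta(y')=1$ we have $\Psi=1/(2\cosh u)$. The operator $\Delta+mV_0\cdot\nabla$, applied in each variable and summed, gives there
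\[
\big(|y|^{-2}+|y'|^{-2}\big)\big(\partial_u^2\Psi+\beta\tanh u\,\partial_u\Psi\big)=-\frac{1+(\beta-2)\tanh^2u}{|y||y'|}\le-\frac1{|y||y'|}.
\]
The cutoff regions contribute at most $Cnn_0$. Also $|V(x-a)-V_0(y)|\le C(\ep/|y|+1)$ on the support of $\theta$. So this part is at most $-n'^2+C\ep n^2+Cnn_0$.

\emph{The remaining interactions.} The bounds on $\psi$ give
\[
|\Gamma_\psi(y,y'')|\le\frac C{|y'|\,(R+\max\{|y|,|y''|\})}.
\]
So this part is at most $C\ep n^2+Cnn_0$.\emph{The control and the moving frame.} These contribute at most $Cn(\|b\|_t+\ep|\dot z_R|)$. By (b), $|\dot z_R|\le Cn+C'(1+\|b\|_t)$.

For small $\ep$ we obtain $\dot Z\le-\frac14n^2+C'(n_0^2+\|b\|_t^2)$. Integrate in time and let $R\to0$. Fatou's lemma gives (c).

{\bf (d).} In the control term of \eqref{wdot}, separate the atom from $\nu_t$ and use $|z_R-a|\le CRP^\df$. With \eqref{atom} this gives
\[
\dot w_R\ge-C\int_{B_{4R}(a)}|b|^2\,d\nu_t-C\nu_t(B_{4R}(a))\|b\|_t^2 .
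\]
The right side tends to zero in $L^1(dt)$, so $m$ is nondecreasing. It is also upper semicontinuous, hence right continuous.

Suppose that $m$ jumps by $\delta>0$ at $t_1$. Apply \eqref{cont} to a cutoff around $a(t_1)$ of radius $K\sqrt{t_1-t}$, with $K$ large. For $t<t_1$ close to $t_1$, the measure $\nu_t$ then has mass at least $\delta/2$ within distance $4K\sqrt{t_1-t}$ of $a(t)$. So $\cN(t)\ge c\delta K^{-1}(t_1-t)^{-1/2}$, which contradicts (c). Hence $m$ is continuous. The last assertion follows from Dini's theorem.

{\bf (e).} Since $a\in H^1$, the function $|x-a(t)|$ is Lipschitz for the parabolic metric. Cover $[s,s+2h]\times B_{r_0/2}(a_0)$, minus the graph of $a$, by cylinders as in Lemma~\ref{L2}, with centres $(t_0,x_0)$ and radii $\varrho=\theta_0|x_0-a(t_0)|$. Take $\theta_0$ small, and choose the cover so that the enlarged cylinders have bounded overlap.

For $t\ge s$, the ball $B_{8\varrho}(x_0)$ avoids $a(t)$, so its mass is at most $2\ep$. For $t<s$, apply \eqref{cont} to a cutoff of radius $|x_0-a(t_0)|/2$; the mass is at most $2\ep+C'\theta_0$. So the lemma applies with $u=b$.

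The sum of the terms $E$ is finite. The terms $\bar m$ involve only times after $s$, and
\[
\bar m^2\le C'\int_{t_0+\varrho^2}^{t_0+2\varrho^2}\cN(t)\int_{B_{8\varrho}(x_0)}\frac{\nu_t(dx)}{|x-a|}\,dt .
\]
Their sum is therefore at most $C'\int\cN^2\,dt$.
\end{proof}

The set $\mathcal S=\{(t,x):\mu_t(\{x\})\ge m_*\}$ is closed, and there are no atoms outside it. So Lemma~\ref{L2} and \eqref{HLS} give
\begin{equation}\label{local}
\mu\in L^2_{\mathrm{loc}}\quad\text{and}\quad\cU[\mu]\in L^2_{\mathrm{loc}}(\mu_t\,dt)\qquad\text{on }([0,T)\times\T)\setminus\mathcal S .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{full}, given Theorem~\ref{main}]
If $\rho_0$ has no atoms, then $m_*>1$ and $\cC=\cX$. Otherwise let $\cI(\mu)<\infty$, and consider the total mass of the atoms of $\mu_t$ that weigh at least $\min_jm_j^0$. It is upper semicontinuous in $t$. By Theorem~\ref{structure} it does not decrease immediately after any time. So it stays at least $1-|\nu_0|$. Any other atom would have mass at most $|\nu_0|<m_*$, which is impossible. Thus all atoms are heavier than $m_*$, and $\mu\in\cC$.
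\end{proof}

\section{Lower bound for large deviations}\label{s5}

A \emph{$\gamma$-path} is a weakly continuous probability solution of
\[
\partial_t\rho=\Delta\rho-\nabla\cdot\big(\rho\,(V_\gamma*\rho+b^\gamma)\big).
\]
Its \emph{energy} is $\iint|b^\gamma|^2\,d\rho_t\,dt$. Suppose that a process satisfies $dX=v_t\,dt+\sqrt2\,dB$ with an adapted drift $v$. By Jensen's inequality, its marginals $\rho$ form a $\gamma$-path of energy at most $\mathbb E\int|v_t-V_\gamma*\rho_t(X_t)|^2dt$.

\begin{proposition}\label{recovery}
Let $\mu\in\cC$ have finite rate, and let $b$ be a control for it. There are $\gamma$-paths $\rho^\gamma$ with $\rho_0^\gamma=\mu_0$ such that, as $\gamma\to0$, $\rho^\gamma\to\mu$ in $\cX$ and the upper limit of their energies is at most $\int_0^T\|b\|_t^2\,dt$.
\end{proposition}

\begin{proof}
Call $t<T$ \emph{reached} if the proposition holds on $[0,t]$ with the following extra property: for every neighbourhood of the atoms of $\mu_t$, we have $\rho^\gamma_t\le\mu_t$ outside that neighbourhood when $\gamma$ is small.

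It suffices to show that every $t<T$ is reached. Indeed, we may then continue on $[t,T]$ with $b^\gamma=0$, use the analogue of \eqref{cont}, and let $t\uparrow T$. So let $s<T$, and suppose that all $t<s$ are reached. We shall show that all times in some interval $[s,s+h]$ are reached.

By a diagonal argument, there are times $s_\gamma\uparrow s$ and $\gamma$-paths on $[0,s_\gamma]$ that converge uniformly to $\mu$ and obey the energy bound. They can be chosen so that $\rho^\gamma_{s_\gamma}\le\mu_{s_\gamma}$ outside neighbourhoods shrinking to the atoms of $\mu_s$. If $s=0$, take $s_\gamma=0$. We call $[s_\gamma,s]$ the \emph{window}.

Apply Proposition~\ref{epoch} to each of the finitely many atoms of $\mu_s$, with common $r_0$ and $h$ and with disjoint balls. Decrease $h$ so that no other atoms occur. With $\nu=\mu^\df$, Proposition~\ref{epoch}(e) and \eqref{local} give
\begin{equation}\label{globalL2}
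\mu_t=\sum_im_i(t)\delta_{a_i(t)}+\nu_t,\qquad\int_s^{s+2h}\Big(\|\nu_t\|_2^2+\int\cU[\nu_t]^2\,d\nu_t\Big)dt<\infty .
\end{equation}

Fix $L\ge2$, let $r$ be small, and put $R=Lr$. Let $z_i$ be the centre $z_r$ of Proposition~\ref{epoch}(b) for the $i$th condensate, extended as a constant for $t\le s$. These curves are bounded in $H^1$ as $r\to0$, and $\sup_t|z_i-a_i|/r\to0$ on $[s,s+2h]$. The \emph{tubes} are the balls $\bar B_r(z_i(t))$.

We let $\gamma\to0$ first and then $r\to0$. The symbols $O(1)$ and $o(1)$ refer to this order of limits, with $L$ fixed. They are uniform in time.

{\bf Step 1: the process.} Put $v=V*\mu+b$. By \eqref{local}, outside $\mathcal S$ the path $\mu$ solves the linear equation $\partial_t\mu=\Delta\mu-\nabla\cdot(\mu v)$, with $v\in L^2_{\mathrm{loc}}(\mu_t\,dt)$.

Let $\zeta_t$ be a smooth cutoff that moves with the $z_i$, vanishes exactly on the balls $\bar B_{r/2}(z_i)$, and equals one outside the balls $B_{3r/4}(z_i)$. Let $\iota$ embed $\T$ in $\R^4$. The image of $\mu_t$ under $x\mapsto\zeta_t(x)(1,\iota(x))$ solves a Fokker--Planck equation with integrable coefficients. These are given by It\^o's formula away from the origin, and vanish at the origin.

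The superposition principle therefore gives a diffusion with drift $v$, started at time $s_\gamma$ from $\mu_{s_\gamma}$ and run until it first meets a tube. Before that time its marginals are at most $\mu_t$. Outside the tubes, we reweight its starting point by $d\rho^\gamma_{s_\gamma}/d\mu_{s_\gamma}\le1$. We call these particles \emph{guided}, and write $\tilde\nu_t\le\mu_t$ for their marginal.

A particle that meets the $i$th tube enters \emph{box} $i$. So does the part of $\rho^\gamma_{s_\gamma}$ that lies in this tube. From then on $Y=X-z_i(t)$ solves
\begin{equation}\label{box}
dY=\big(V_\gamma*\beta_t^i-\nabla W\big)(Y)\,dt+\sqrt2\,dB,\qquad W(y)=-A\log\big(1-|y|^2/R^2\big).
\end{equation}
Here $\beta^i_t$ is the marginal of $Y$ on the event that the particle is in box $i$, and $A\ge1$ is a large constant depending only on the kernel. Since $V_\gamma$ is Lipschitz and $W$ is convex, the usual contraction argument solves \eqref{box}. The function $W$ is a Lyapunov function, so $|Y|<R$ at all times.

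The mass $M_i=|\beta^i|$ is nondecreasing. We extend $\rho^\gamma$ to $[s_\gamma,s+2h]$ by
\[
\rho^\gamma_t=\tilde\nu_t+\sum_i\beta^i_t(\cdot-z_i).
\]
Outside the half tubes, $\rho^\gamma_{s_\gamma}\le\mu_{s_\gamma}$ and the difference tends weakly to zero. So it tends to zero in total variation there. It follows that $M_i(s_\gamma)-\mu_{s_\gamma}(\bar B_r(z_i))\to0$ as $\gamma\to0$. In particular $\liminf_\gamma M_i(s_\gamma)\ge m_*$ and $M_i(s_\gamma)=m_i(s)+o(1)$.

{\bf Step 2: the mass of a box.} Let $4r\le\varrho\le r_0/4$ and $y=x-z_i$. Take a smooth nonincreasing function $\psi(|y|)$ that equals a constant $\ell\ge\log(\varrho/2r)$ for $|y|\le r$ and vanishes for $|y|\ge2\varrho$. We require that $|\psi'|\le1/|y|$ and $|\Delta\psi|\le C/|y|^2$, and that $\Delta\psi=0$ for $2r\le|y|\le\varrho$.

The measure $\mu-\tilde\nu$ is nonnegative, has mass $\sum_jM_j$, and satisfies
\[
d(\mu-\tilde\nu)(\psi)=(\mu-\tilde\nu)\big(\Delta\psi+(v-\dot z_i)\cdot\nabla\psi\big)\,dt+\ell\,dM_i .
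\]
The window contributes nothing as $\gamma\to0$, by \eqref{local}. After time $s$ we have $\mu-\tilde\nu\le\nu$ on the support of $\nabla\psi$. So the Laplacian contributes $O(1)$, by Proposition~\ref{epoch}(a).

The condensate attracts: on this support, $(v-\dot z_i)\cdot y/|y|\le-2/|y|+\mathcal E$, where $\mathcal E=|b|+|\dot z_i|+C\cU[\nu]+C'$. Hence $(v-\dot z_i)\cdot\nabla\psi\ge-\mathcal E^2$, and $\iint\mathcal E^2d\nu\,dt=O(1)$ by \eqref{globalL2}. We conclude that
\[
(\mu_t-\tilde\nu_t)(B_{2\varrho}(z_i))\ge M_i(t)-\frac{O(1)}{\log(\varrho/r)} .
\]
Applying this to the other boxes gives the reverse inequality, with an error of the same form. The left side lies between $m_i$ and $m_i+\nu_t(B_{3\varrho}(a_i))$. So on $[s,s+2h]$,
\begin{equation}\label{mass}
|M_i-m_i|\le\nu_t(B_{3\varrho}(a_i))+\frac{O(1)}{\log(\varrho/r)} .
\end{equation}
Taking $\varrho=\sqrt r$ and using Proposition~\ref{epoch}(d), we get
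\begin{equation}\label{small}
\eta:=\max_i\sup_t|M_i-m_i|=o(1),\qquad|\nu_t-\tilde\nu_t|=\sum_i(M_i-m_i)=o(1).
\end{equation}

Now drop the index $i$. Put $\varrho_j=2^jr$ and $\alpha_j=\nu_t(B_{3\varrho_j}(a))$. By \eqref{mass},
\[
|M-m|^2\le2\eta\alpha_j+O(1)\min\{\eta,1/j\}^2\qquad\text{when }\varrho_j\le r_0/4 .
\]
Moreover $\sum_j(\alpha_j/\varrho_j)^2\le C\cN^2$, and $\int\alpha_j\,dt\le C'\varrho_j^2$. Summing over dyadic annuli yields
\begin{equation}\label{monopole}
\int_s^{s+2h}|M-m|^2\int_{|y|\ge r}\frac{d\nu_t}{|y|^2}\,dt\le C\eta\int\cN^2\,dt+O(1)\sum_{j\ge0}\min\{\eta,1/j\}^2=o(1).
\end{equation}

{\bf Step 3: the box stays concentrated.} Let $q(y)=|y|^2/(R^2-|y|^2)^2$. Then
\[
|\nabla W|^2=4A^2q\ge\frac{4W}{R^2},\qquad\Big|\nabla^2W-\frac{2A}{R^2}\mathrm{Id}\Big|\le CAq .
\]
On any segment, $q$ is largest at an endpoint. Apply It\^o's formula and symmetrize the interaction. For large $A$ we obtain
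\begin{equation}\label{Wito}
d\beta(W)+\tfrac12\beta(|\nabla W|^2)\,dt\le\frac A{R^2}D_\gamma\,dt+\frac{2A}{L^2}\,dM,\qquad D_\gamma=4M-\frac4{m_*}\iint\vartheta_\gamma(y-y')\,d\beta\,d\beta .
\end{equation}

We claim that every weak limit of $D_\gamma$, as $\gamma\to0$, is nonpositive. Since $D_\gamma$ is bounded, \eqref{Wito} bounds the flux $\beta\nabla W$ uniformly in $\gamma$. By Helly's theorem, $\beta_t$ converges along a subsequence to some $\bar\beta_t$, and $|\bar\beta_t|\ge m_*$ for $t>s$. By \eqref{relax}, the limit satisfies the hypothesis of Lemma~\ref{defect}. Hence the limit of $D_\gamma$ is
\[
4|\bar\beta^\df|-\frac4{m_*}\iint_{y\ne y'}d\bar\beta\,d\bar\beta\le4|\bar\beta^\df|\Big(1-\frac{|\bar\beta|}{m_*}\Big)\le0 .
\]

Also $\beta_{s_\gamma}(W)=o(1)$. Integrating \eqref{Wito} therefore gives
\begin{equation}\label{F1}
\int\beta(|\nabla W|^2)\,dt\le\frac C{L^2}+o(1),\qquad\int\beta(|y|^2)\,dt=O(1)\,r^4 .
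\end{equation}
Gr\"onwall's lemma gives $\beta_t(W)\le o(1)+C\int_{s_\gamma}^te^{-(t-t')/R^2}dM(t')$. The last integral is $o(1)$, by \eqref{small} and the continuity of $m$. Thus
\begin{equation}\label{F2}
\sup_t\beta_t(|y|^2)=o(1)\,r^2 .
\end{equation}

{\bf Step 4: the outer part of a box.} Let $\beta'$ be the restriction of $\beta$ to $|y|>r/2$. By \eqref{F2}, $|\beta'|=o(1)$. We claim that
\begin{equation}\label{F3}
\int_{s_\gamma}^{s+h}\|\beta'_t\|_2^2\,dt=O(1).
\end{equation}
Cover the shell $\{r/2\le|y|\le R\}$, over this time interval, by cylinders of radius $\theta_0r$ centred at times in $[s,s+h]$. Take $\theta_0$ small, so that the enlarged cylinders lie in $\{r/4\le|y|\le2R\}$, and choose them with bounded overlap. We apply Lemma~\ref{L2} to $\rho^\gamma$.

Before $s_\gamma$ we take $k=V_\gamma$ and $u=b^\gamma$, or the extension of Section~\ref{s2} at negative times. After $s_\gamma$ we take $k(x,x')=\mathsf h(x)\mathsf h(x')V_\gamma(x-x')$, where $\mathsf h\le1$ is the density of the box with respect to $\rho^\gamma$. The drift then satisfies
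\[
|u|^2\rho^\gamma\le|v|^2\tilde\nu+|\dot z-\nabla W|^2\beta .
\]
The mass of $\mu$ in these cylinders is small, as in the proof of Proposition~\ref{epoch}(e). The same holds for $\rho^\gamma$: before $s_\gamma$ by convergence, and afterwards by \eqref{F2}.

In the enlarged shell, $|v|\le|b|+C\cU[\nu]+C/r$ after time $s$. So the sum of the terms $E$ is $O(1)$, by \eqref{globalL2}, \eqref{F1} and Proposition~\ref{epoch}(a). The last two bounds also give $\sum\bar m=O(1)$. This proves \eqref{F3}.

{\bf Step 5: the energy.} On $[s,s+h]$, the control of a guided particle is $v-V_\gamma*\rho^\gamma=b+e$, where
\[
e=V*(\nu-\tilde\nu)+(V-V_\gamma)*\tilde\nu+\sum_i\big[m_iV(x-a_i)-V_\gamma*\beta^i(x-z_i)\big].
\]
We show that $e=o(1)$ in $L^2(\tilde\nu_t\,dt)$. For the first term, use \eqref{HLS}, \eqref{globalL2} and \eqref{small}. The second tends to zero as $\gamma\to0$, by dominated convergence. For $|y|\ge r$, a Taylor expansion and \eqref{F2} bound each bracket by
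\[
C\frac{|M-m|}{|y|}+o(1)\frac r{|y|^2}+C1_{\{|y|\le2R\}}\,\cU[\beta'](y).
\]
These three terms are $o(1)$ in $L^2(\tilde\nu_t\,dt)$. This follows, in turn, from \eqref{monopole}, from Proposition~\ref{epoch}(a), and from \eqref{HLS} with \eqref{F3} and $|\beta'|=o(1)$.

The control of a particle in box $i$ is $e'-\nabla W$, where
\[
e'=\dot z_i-V_\gamma*\tilde\nu(x)-\sum_{j\ne i}V_\gamma*\beta^j(x-z_j).
\]
Suppose first that $|y|\le r/2$. Since $\tilde\nu$ vanishes in the tube, Proposition~\ref{epoch}(b) gives
\[
|e'-b(a_i)|\le C\cN_r+C\int\frac{d(\nu-\tilde\nu)}{|x'-a_i|}+o(1)(1+\|b\|_t).
\]
This is $o(1)$ in $L^2(dt)$, by \eqref{small}, Proposition~\ref{epoch}(c) and dominated convergence.

Suppose next that $|y|>r/2$. Then
\[
|e'|\le|\dot z_i|+C'(1+\cN)+C\,\cU[1_{B_{2R}(z_i)}\nu].
\]
This is $o(1)$ in $L^2(\beta'_t\,dt)$. For the first two terms use $|\beta'|=o(1)$. For the last use \eqref{HLS}, \eqref{F3} and $\int\|1_{B_{2R}(z_i)}\nu\|_2^2\,dt\to0$.

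In the window, apart from $\nabla W$, the controls are bounded by $C/r$, by $|b|$ on guided particles, and by the fields of $\mu$ and $\beta'$ restricted to the complement of the half tubes. By \eqref{local}, \eqref{HLS} and \eqref{F3}, their energy tends to zero as $\gamma\to0$.

We now add the contributions, using \eqref{F1}, $\tilde\nu\le\nu$ and $M_i\le m_i+o(1)$. For each $t\in[s,s+h]$, the energy on $[s_\gamma,t]$ is at most
\[
\Big[\Big(\int_s^t\|b\|_{t'}^2\,dt'\Big)^{1/2}+\frac{C}L\Big]^2+o(1).
\]
By \eqref{small} and \eqref{cont}, the distance from $\rho^\gamma$ to $\mu$ is $o(1)$. Outside the balls $B_R(z_i)$ we have $\rho^\gamma=\tilde\nu\le\mu$. A diagonal argument, with $r\to0$ and then $L\to\infty$, shows that $t$ is reached.
\end{proof}

\begin{proof}[Proof of \eqref{LB} in Theorem~\ref{main}]
Let $\mu\in O\cap\cC$ have finite rate and control $b$. Take $\rho^\gamma$ from Proposition~\ref{recovery}, with $\gamma=\gamma_N$. By superposition, it is the family of marginals of a diffusion with drift $V_\gamma*\rho^\gamma+b^\gamma$.

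Let $\mathbb Q_N$ be the law of $N$ independent such diffusions. For each $j$, we condition $\lfloor Nm_j^0\rfloor$ of them to start at $a^0_j$, and we condition the others to start outside the atoms. The average of their laws has density $1+O(1/N)$ with respect to the unconditioned law. Since $|V_\gamma|\le C/\gamma$, independence gives
\[
\mathbb E_{\mathbb Q_N}\big|V_\gamma*(\mu^N_t-\rho^\gamma_t)(X^i_t)\big|^2\le\frac{C'}{N\gamma^2}\to0 .
\]
Let $\PP_N$ be the law of \eqref{particles}. Girsanov's theorem, with localization and lower semicontinuity of the entropy, gives
\[
\limsup_N\frac1NH(\mathbb Q_N|\PP_N)\le\cI_0(\mu_0)+\frac14\limsup_N\iint|b^\gamma|^2d\rho^\gamma_t\,dt\le\cI_0(\mu_0)+\frac14\int_0^T\|b\|_t^2\,dt .
\]
This bound and the exponential tightness of Section~\ref{s6} make $\mu^N$ tight under $\mathbb Q_N$. At each fixed time, $\mu^N_t\to\mu_t$ in probability by independence. Hence $\mathbb Q_N(\mu^N\in O)\to1$. The entropy inequality
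\[
\log\frac{\PP_N(A)}{\mathbb Q_N(A)}\ge-\frac{H(\mathbb Q_N|\PP_N)+1}{\mathbb Q_N(A)},
\]
applied to $A=\{\mu^N\in O\}$, now gives \eqref{LB}.
\end{proof}

\section{Upper bound for large deviations}\label{s6}

\begin{proof}[Proof of \eqref{UB} in Theorem~\ref{main}]
For smooth $\phi$, the process $\mu^N_t(\phi)$ has drift at most $C\|\nabla^2\phi\|_\infty$. Its martingale part has quadratic variation at most $2\|\nabla\phi\|_\infty^2/N$ per unit time. Since $\mathcal P(\T)$ is compact, the exponential martingale inequality gives exponential tightness in $\cX$.

It therefore suffices to prove the following. If
\begin{equation}\label{hyp}
\limsup_N\frac1N\log\PP\big(\mu^N\in B_\delta(\mu)\big)>-K\qquad\text{for every }\delta>0,
\end{equation}
then $\cI(\mu)\le K$.

For $\varphi\in C(\T)$ and $\phi\in C^\infty([0,T]\times\T)$ define
\begin{align*}
\Lambda^N_{\varphi,\phi}(\mu)={}&\mu_0(\varphi)-\frac1N\log\mathbb E\,e^{N\mu_0^N(\varphi)}+\mu_T(\phi_T)-\mu_0(\phi_0)\\
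&-\int_0^T\Big[\mu_t\big(\partial_t\phi+\Delta\phi+|\nabla\phi|^2\big)+\iint\vartheta_{\gamma_N}\Gamma_\phi\,d\mu_t\,d\mu_t\Big]dt .
\end{align*}
By It\^o's formula, $\mathbb E\exp(N\Lambda^N_{\varphi,\phi}(\mu^N))=1$. Hence $\PP(\Lambda^N_{\varphi,\phi}(\mu^N)>K)\le e^{-NK}$.

Choose a dense sequence of pairs $(\varphi_j,\phi_j)$. By \eqref{hyp}, there are integers $N_n\to\infty$ and paths $\mu^n\in B_{1/n}(\mu)$ such that $\Lambda^{N_n}_{\varphi_j,\phi_j}(\mu^n)\le K$ for all $j\le n$. Pass to the limit using \eqref{relax}, and take the supremum over $\varphi$. For a single family $\lambda$ and all $\phi$, we obtain
\begin{equation}\label{dual}
\cI_0(\mu_0)+\mu_T(\phi_T)-\mu_0(\phi_0)-\int_0^T\Big[\mu_t\big(\partial_t\phi+|\nabla\phi|^2\big)+\cA^{\lambda_t}(\mu_t,\phi)\Big]dt\le K .
\end{equation}
By the Riesz representation theorem, there is a field $b$ such that
\[
\partial_t\mu=\cA^\lambda(\mu,\cdot)-\nabla\cdot(\mu b),\qquad\cI_0(\mu_0)+\frac14\int_0^T\|b\|_t^2\,dt\le K .
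\]
Lemma~\ref{defect} shows that $\mu$ solves the skeleton equation with control $b$. Hence $\cI(\mu)\le K$.

Finally, the set $\{\cI\le K\}$ is equicontinuous by \eqref{cont}. Its limit points satisfy \eqref{dual}, by the remark after \eqref{relax} and the lower semicontinuity of $\cI_0$. So it is compact.
\end{proof}

\end{document}
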